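\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,url}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\scol}{scol}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\En}{\mathrm{H}}

\begin{document}

\title[The cop number when forbidding a minor]{Nearly optimal bounds on the cop number when forbidding a minor, in graphs of small diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andreae (1986) showed that $O(t^2)$ cops suffice on every connected $K_t$-minor-free graph. We show that $O(tD^3\log^4(tD))$ cops suffice when the graph has diameter $D$. Some $K_t$-minor-free graphs of diameter $O(\log t)$ need $t^{1-o(1)}$ cops, so this determines the exponent for graphs of diameter $t^{o(1)}$. In the corresponding range we also obtain the optimal exponent $1/2$ for $K_{2,t}$-minor-free graphs, $K_{3,t}$-minor-free graphs and graphs of genus $g$. We do not improve the bound for $K_t$-minor-free graphs of arbitrary diameter.
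\end{abstract}

\maketitle

\section{Introduction}

Cops and robbers is a pursuit game for two players on a finite connected graph $G$ \cite{NW,Q,AF}. The first player places some cops on vertices of $G$, the second then places a robber, and the players take turns, with the cops going first. In a turn, each of the player's pieces crosses one edge or stays where it is. Nothing is hidden, and the cops win if one of them ever shares a vertex with the robber. The \emph{cop number} $c(G)$ is the least number of cops that can force a win.

Topological restrictions on $G$ keep the cop number small. Three cops suffice on planar graphs \cite{AF}, and $\frac43g+\frac{10}3$ suffice on graphs of genus $g$ \cite{BELP}. Bonato and Mohar \cite{BM} conjectured that the right answer for genus $g$ is $g^{1/2+o(1)}$. For graphs of treewidth $k$, Joret, Kami\'nski and Theis \cite{JKT} proved the bound $k/2+1$.

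Each of these classes excludes a minor. Recall that $G$ is \emph{$H$-minor-free} if no graph isomorphic to $H$ can be obtained from a subgraph of $G$ by contracting edges. The general result for such graphs is due to Andreae.

\begin{thm}\cite{And}\label{thm:andreae}
Suppose that $h$ is a vertex of a graph $H$ and that every vertex of $H-h$ has a neighbour in $H-h$. Then every connected $H$-minor-free graph has cop number at most $|E(H-h)|$.
\end{thm}

Kenter, Meger and Turcotte \cite{KMT} refined Andreae's strategy. They obtained the bounds $\lfloor (t-2)^2/2\rfloor$, $t$ and $\lceil (t+1)/2\rceil$ when the forbidden minor is $K_t$, $K_{3,t}$ and $K_{2,t}$, respectively. These bounds are still proportional to the number of edges of the forbidden minor.

Bollob\'as, Kun and Leader \cite{BKL} asked for the true growth rate for $K_t$. They observed that a bound $O(t^{2-\varepsilon})$ would imply the weak form of Meyniel's conjecture, namely that $n$-vertex graphs have cop number $O(n^{1-\delta})$ for some $\delta>0$. Erde \cite{Erde} recently proved this consequence directly, and reports that Geneson independently obtained essentially the same bound. Erde's key result is that $O(D\sqrt n\log n\log(\Delta+1))$ cops suffice on a graph with $n$ vertices, diameter $D$ and maximum degree $\Delta$. Bose, Esperet, Hodor, Joret, Micek and Rambaud \cite{Bose} asked for sublinear bounds in terms of structural parameters instead of $n$, and proved the bound $k/2^{(1-o(1))\sqrt{\log k}}$ for graphs of vertex cover number $k$.

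Our main result is a square-root bound in which a structural parameter takes the place of $n$. It needs a few definitions and is stated in Section~\ref{sec:main}. Its principal consequence is the following.

\begin{thm}\label{thm:Kt}
If $G$ is a connected $K_t$-minor-free graph $(t\geq4)$ of diameter $D\geq 1$, then
\[c(G)=O\bigl(tD^3\log^4(tD)\bigr).\]
\end{thm}

We obtain the following applications.
\begin{itemize}
\item The largest cop number of a $K_t$-minor-free graph of diameter at most $D$ is $t^{1+o(1)}$ whenever $C\log t\leq D\leq t^{o(1)}$, for a suitable constant $C$.
\item For $K_{2,t}$-minor-free and $K_{3,t}$-minor-free graphs, $O(\sqrt t\,D^3\log^4(tD))$ cops suffice. The exponent $1/2$ is optimal already for $D=3$.
\item The conjecture of Bonato and Mohar holds for graphs of diameter $g^{o(1)}$.
\item For every $H$, the bound of Theorem~\ref{thm:andreae} can be replaced by its square root, multiplied by $D$ and by logarithmic factors, one of which is $\log|V(G)|$.
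\item With no assumption on the diameter, $O(\sqrt k\log^2k)$ cops suffice on graphs of vertex cover number $k$.
\end{itemize}
Theorem~\ref{thm:Kt} improves on Andreae's bound only for $D$ up to about $t^{1/3}$. The question of Bollob\'as, Kun and Leader remains open for graphs of unrestricted diameter.

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:guard} we show how to guard a set of vertices with about the square root of the obvious number of cops. Section~\ref{sec:main} contains the main result, and Section~\ref{sec:applications} derives the applications.

\section{Notation}\label{sec:notation}

Graphs are finite and simple. We write $[n]=\{1,\dots,n\}$, and $[a,b]$ for the set of integers from $a$ to $b$. The logarithm $\log$ has base $2$, and all implied constants are absolute. A \emph{walk} is a sequence of vertices in which consecutive terms are equal or adjacent.

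We divide the game into \emph{steps}. In step $i$ the robber moves to a vertex $x_i$, and then the cops move. The cops pass their opening turn. Whenever we start a new strategy for a group of cops, we may reset their clock, so that time $0$ is the end of the current step and $x_0$ is the robber's current vertex. The cops \emph{guard} a set $A$ \emph{during} an interval $I$ if, whenever $i\in I$ and $x_i\in A$, the robber is captured by the end of step $i$.

We write $\En$ for entropy and $\MI$ for mutual information. We use the chain rule, the fact that conditioning does not increase entropy, and the fact that a variable taking $N$ values has entropy at most $\log N$; see \cite{CT}. If $P$ and $Q$ are distributions on a finite set and $P$ is positive on the support of $Q$, then Jensen's inequality gives
\begin{equation}\label{eq:jensen}
P(\operatorname{supp}Q)=\mathbb E_Q\,\frac PQ\ \geq\ 2^{-\mathbb E_Q\log(Q/P)}.
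\end{equation}

\section{Guarding vertices}\label{sec:guard}

Our main tool lets the cops intercept the robber at any of $N$ prescribed pairs of a vertex and a time, provided that he first passes some checkpoints. Its cost is roughly $\sqrt N$. It does not depend on the size of the graph, and the number of checkpoints enters only through its logarithm.

\begin{thm}\label{thm:intercept}
Let $G$ be a connected graph of diameter $D\geq1$ and let $\emptyset\neq X\subseteq V(G)$. Let $I_1,\dots,I_J$ be intervals of $\ell$ integers each, such that $\min I_j\geq\max I_{j-1}+D$ for all $j\in[J]$, where $\max I_0=0$. Let $\Omega$ be a non-empty set of at most $2^J$ pairs $(v,\tau)$ with $v\in V(G)$ and $\tau>\max I_J$. Suppose that
\[K>2\ell J\sqrt{|\Omega|}\,\ln(2\ell|X|).\]
Then, from any position at time $0$, a group of $K$ cops has a strategy with the following property. If the robber visits $X$ during each of $I_1,\dots,I_J$ and $(x_\tau,\tau)\in\Omega$, then he is captured by the end of step $\tau$.
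\end{thm}

\begin{proof}
Fix $x_0$, let $T$ be the largest time occurring in $\Omega$, and put $p=1/(2\ell\sqrt{|\Omega|})$. Throughout the proof, play continues until step $T$ and captures are ignored.

An \emph{itinerary} is a tuple $\sigma=(s_1,y_1,\dots,s_J,y_J,\omega)$ with $s_j\in I_j$, $y_j\in X$ and $\omega=(v,\tau)\in\Omega$. We call $\omega$ its \emph{target}. A walk $x_0,\dots,x_T$ \emph{follows} $\sigma$ if $x_\tau=v$ and, for each $j$, its first visit to $X$ during $I_j$ is to the vertex $y_j$ at time $s_j$. Discard the itineraries that no walk from $x_0$ follows. At most $(\ell|X|)^J|\Omega|\leq(2\ell|X|)^J$ remain, and we may assume that at least one does.

We first study the \emph{secret game}, which has a single cop, whose position after step $i$ is denoted by $z_i$. The robber secretly chooses an itinerary, with target $(v,\tau)$ say. The players then move as usual and see each other's moves, but the robber must produce a walk that follows his itinerary. The cop wins if $z_\tau=v$.

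\begin{claim}\label{claim:one}
For every $z_0$, the cop has a mixed strategy that wins the secret game with probability at least $p$ against every strategy of the robber.
\end{claim}

\begin{proof}
By the minimax theorem, it is enough to find a good response to each mixed strategy of the robber. Fix one. It is a random pure strategy, consisting of an itinerary and a rule that determines $x_i$ from $z_0,\dots,z_{i-1}$. In particular, the law of the itinerary does not depend on what the cop does.

\smallskip
\emph{Choosing when to start.} Write $F_j=(s_1,y_1,\dots,s_j,y_j)$. By the chain rule,
\[\sum_{j=1}^J\MI(\omega;s_j,y_j\mid F_{j-1})\leq\log|\Omega|\leq J.\]
Hence we can fix $j$ such that
\begin{equation}\label{eq:quiet}
\MI(\omega;y_j\mid F_{j-1},s_j)\leq\MI(\omega;s_j,y_j\mid F_{j-1})\leq1.
\end{equation}
The cop stands still until time $\max I_{j-1}$, by which time he has seen $F_{j-1}$. He then guesses $s_j$ uniformly at random from $I_j$. The guess is correct with probability $1/\ell$, independently of the robber's pure strategy. So it suffices to show that a cop who is told $s_j$ at this moment can win with probability at least $1/(2\sqrt{|\Omega|})$.

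Condition on the values of $F_{j-1}$ and of $s=s_j$. Let $\mu$ denote the conditional law of $(\omega,y_j)$, and also its marginals and conditionals. Let $\iota$ be the mutual information of $\omega$ and $y_j$ under $\mu$. We show that the cop can win with conditional probability at least $2^{-\iota}/\sqrt{|\Omega|}$. This is enough, since the average of $\iota$ is at most $1$ by \eqref{eq:quiet} and the function $\iota\mapsto2^{-\iota}$ is convex.

\smallskip
\emph{The law of the play.} The cop draws a vertex $z_s$ according to the $\mu$-law of $y_j$, using fresh randomness. He goes there along a route fixed in advance for each destination, and waits until time $s$. He has at least $D$ steps for this. The robber is at $x_s=y_j$ at time $s$.

For $i\geq s$, let $h_i=(x_s,z_s,\dots,x_i,z_i)$, and let $\bar h_i=(z_s,x_s,\dots,z_i,x_i)$ be the same history with the roles exchanged. The history $h_{i-1}$ determines all moves of the cop before step $i$. Let $\pi(x_i\mid\omega,h_{i-1})$ be the conditional probability that the robber's rule answers these moves with $x_i$, given that his target is $\omega$ and that his rule answers them with $x_s,\dots,x_{i-1}$ at times $s,\dots,i-1$. This depends only on the robber's mixed strategy. If the cop chooses each later move $z_i$ with some probability $\kappa(z_i\mid h_{i-1},x_i)$, then the law of $(\omega,h_T)$ is
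\[P(\omega,h_T)=\mu(\omega,x_s)\,\mu(z_s)\prod_{i=s+1}^T\pi(x_i\mid\omega,h_{i-1})\,\kappa(z_i\mid h_{i-1},x_i).\]

\smallskip
\emph{Two robbers.} To choose $\kappa$, consider the distribution
\[Q(\omega,h_T)=\mu(\omega)\,\mu(x_s\mid\omega)\,\mu(z_s\mid\omega)\prod_{i=s+1}^T\pi(x_i\mid\omega,h_{i-1})\,\pi(z_i\mid\omega,\bar h_{i-1}).\]
It describes two robbers with the same target, each of whom takes the other for the cop. Generate their walks one step at a time. By induction, each walk is one that the robber's strategy with target $\omega$ produces with positive probability against the other walk. Therefore every conditional probability that is needed is defined. For the same reason, $z_\tau=v$ on the support of $Q$, where $\omega=(v,\tau)$. Note also that $Q$ is invariant under $h_T\mapsto\bar h_T$.

The cop uses
\[\kappa(z_i\mid h_{i-1},x_i)=Q(z_i\mid h_{i-1},x_i),\]
and stands still if the conditioning event has $Q$-probability zero. These moves are legal, and choosing them does not require knowing $\omega$. The cop wins on the support of $Q$, and $P$ is positive there. Since $Q(z_i\mid\omega,h_{i-1},x_i)=\pi(z_i\mid\omega,\bar h_{i-1})$, we have
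\begin{equation}\label{eq:KL}
\mathbb E_Q\log\frac QP=\iota+\sum_{i=s+1}^T\MI(\omega;z_i\mid h_{i-1},x_i).
\end{equation}
Here and below, entropies and informations are computed under $Q$.

\smallskip
\emph{The cop pays for at most half of the information.} Given $\omega$ and $h_{i-1}$, the moves $x_i$ and $z_i$ are independent. Hence
\begin{align*}
\MI(\omega;z_i\mid h_{i-1},x_i)&=\En(z_i\mid h_{i-1},x_i)-\En(z_i\mid\omega,h_{i-1})\\
&\leq\En(z_i\mid h_{i-1})-\En(z_i\mid\omega,h_{i-1})
=\MI(\omega;z_i\mid h_{i-1})=\MI(\omega;x_i\mid h_{i-1}),
\end{align*}
where the last equality is the symmetry of $Q$. The first and last expressions add up to $\MI(\omega;x_i,z_i\mid h_{i-1})$, so the first is at most half of this. By the chain rule, the sum in \eqref{eq:KL} is at most $\frac12\En(\omega)\leq\frac12\log|\Omega|$. By \eqref{eq:jensen}, the cop wins with probability at least $2^{-\iota}/\sqrt{|\Omega|}$.
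\end{proof}

By Kuhn's theorem \cite{Kuhn}, the strategy of Claim~\ref{claim:one} may be taken to be behavioural. This means that each move is drawn with fresh randomness from a distribution determined by the visible history. Give each of the $K$ cops such a strategy for his own starting vertex. The cops use independent randomness and ignore one another. Say that the robber \emph{completes} an itinerary with target $(v,\tau)$ if his walk follows it and no cop is on $v$ after step $\tau$.

\begin{claim}\label{claim:many}
Fix a deterministic strategy for the robber against the $K$ cops, and an itinerary $\sigma$. The probability that he completes $\sigma$ is at most $(1-p)^K$.
\end{claim}

\begin{proof}
At any moment of play and for each cop $C$, let $u_C$ be the largest probability with which a robber holding $\sigma$ could win the secret game against $C$ alone, starting from the current history. Put $u_C=0$ if the robber's moves so far cannot be extended to a walk that follows $\sigma$. Initially $u_C\leq1-p$.

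A move of the robber cannot increase any $u_C$. A move of $C$ preserves $u_C$ in expectation, and the moves of different cops are independent given the history. Hence $\prod_Cu_C$ is a supermartingale. After step $T$ it equals $1$ if the robber has completed $\sigma$, and $0$ otherwise.
\end{proof}

We have $(1-p)^K\leq e^{-pK}<(2\ell|X|)^{-J}$. So against each deterministic strategy of the robber, there is a play of the cops in which he completes no itinerary. Finite games of perfect information are determined, and therefore the cops have a strategy under which he never completes an itinerary. This strategy has the required property.
\end{proof}

We can always take $X=V(G)$, at the cost of a factor $\log|V(G)|$. To avoid this factor we force the robber to visit a smaller set regularly, using the following property.

\begin{definition}\label{def:sparse}
Let $d\geq1$ be an integer and let $\beta\geq1$. A graph $G$ is \emph{$(d,\beta)$-sparse} if for every $Y\subseteq V(G)$, every family of pairwise disjoint connected subgraphs of $G-Y$, each having at least $d$ neighbours in $Y$, has at most $\beta|Y|$ members.
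\end{definition}

\begin{lem}\label{lem:checkpoints}
Let $G$ be a connected $(d,\beta)$-sparse graph of diameter $D\geq1$, let $A\subseteq V(G)$ and let $T\geq1$. There is a set $X\supseteq A$ with $|X|\leq(1+2\beta dD)^T|A|$ such that, from any position at time $0$, a group of $2dT$ cops can ensure the following. If $x_i\in A$ for some $i\leq T$ and the robber is not captured by the end of step $i$, then he has visited $X$ during every interval of $2D$ integers contained in $[0,i]$.
\end{lem}

\begin{proof}
Put $X_0=A$. Given $X_k$, choose a maximal family of pairwise disjoint connected subgraphs of $G-X_k$, each with at most $2dD$ vertices and at least $d$ neighbours in $X_k$. Obtain $X_{k+1}$ by adding their vertices to $X_k$. Then $|X_{k+1}|\leq(1+2\beta dD)|X_k|$, and we take $X=X_T$.

For $x\notin X_{k+1}$, let $\Pi_k(x)$ be the set of vertices of $X_k$ that are joined to $x$ by a path of length at most $2D$ with no other vertex in $X_{k+1}$. For $x\in X_{k+1}$, let $\Pi_k(x)=\emptyset$. We have $|\Pi_k(x)|<d$. Otherwise, take such paths to $d$ different vertices and delete their last vertices. Their union could be added to the family, contrary to its maximality.

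Split the cops into two squads of $dT$ cops, which are sent out alternately at times $0,D,2D,\dots$. The squad sent out at time $qD$ occupies $\bigcup_{k<T}\Pi_k(x_{qD})$ by the end of step $(q+1)D$, and stays there until the end of step $(q+2)D$.

Suppose that an uncaptured robber is on $X_k$ at a time $i'\geq D$, where $k<T$. Choose $q$ with $(q+1)D\leq i'<(q+2)D$. If none of $x_{qD},\dots,x_{i'-1}$ belonged to $X_{k+1}$, then $x_{i'}\in\Pi_k(x_{qD})$ and he would be captured. So he was on $X_{k+1}$ at some earlier time, fewer than $2D$ steps before $i'$.

Apply this repeatedly, starting from $x_i\in X_0$. We obtain times $i=i_0>i_1>\dots>i_r$ with $x_{i_k}\in X_k$, consecutive differences less than $2D$, and $i_r<D$. The condition $k<T$ holds at each application, since $k\leq i-i_k<T$. Every interval of $2D$ integers in $[0,i]$ contains one of these times.
\end{proof}

We will use the two results in the following form.

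\begin{cor}\label{cor:window}
Let $G$ be a connected graph with $n\geq2$ vertices and diameter $D$. Let $J$ and $s$ be positive integers, put $T=3JD$, and suppose that $2sT\leq2^J$. From any position at time $0$, any non-empty set $A$ of at most $s$ vertices can be guarded during $[T,2T]$ by
\begin{enumerate}[(a)]
\item $O(\sqrt{sD}\,J^{3/2}\log n)$ cops, and by
\item $O\bigl(dJD+\sqrt s\,(JD)^{5/2}\log(2\beta dD)\bigr)$ cops if $G$ is $(d,\beta)$-sparse.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Omega=A\times[T,2T]$, so that $|\Omega|\leq2sT\leq2^J$. For (a), apply Theorem~\ref{thm:intercept} with $X=V(G)$, $\ell=1$ and $I_j=\{jD\}$.

For (b), apply Lemma~\ref{lem:checkpoints} with $2T$ in place of $T$. It uses $4dT$ cops and gives a set $X$. Since $\log s\leq J$, we have $\ln(4D|X|)=O(JD\log(2\beta dD))$. A second group of cops follows Theorem~\ref{thm:intercept} with this $X$, with $\ell=2D$ and with $I_j=[(3j-2)D,\,3jD-1]$. This group has size
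\[O\bigl(DJ\cdot\sqrt{sJD}\cdot JD\log(2\beta dD)\bigr).\]
A robber who is on $A$ at a time in $[T,2T]$ and has escaped the first group has visited $X$ during each $I_j$. He is therefore captured by the second group.
\end{proof}

\section{Main result}\label{sec:main}

The structural parameter in our bound was introduced by Kierstead and Yang \cite{KY}.

\begin{definition}
Fix a linear order on $V(G)$. A vertex $u$ is \emph{strongly $r$-reachable} from $y$ if $u\leq y$ and there is a $y$--$u$ path of length at most $r$ whose internal vertices are all greater than $y$. In particular, $y$ is strongly $r$-reachable from itself. The \emph{strong $r$-colouring number} $\scol_r(G)$ is the least $s$ such that, for some order, at most $s$ vertices are strongly $r$-reachable from each vertex.
\end{definition}

\begin{thm}\label{thm:main}
Let $G$ be a connected graph with $n\geq2$ vertices and diameter $D$. Let $J$ and $s$ be positive integers such that $\scol_{12JD}(G)\leq s$ and $6JDs\leq2^J$. Then
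\begin{enumerate}[(a)]
\item $c(G)=O(\sqrt{sD}\,J^{3/2}\log n)$, and
\item $c(G)=O\bigl(dJD+\sqrt s\,(JD)^{5/2}\log(2\beta dD)\bigr)$ if $G$ is $(d,\beta)$-sparse.
\end{enumerate}
\end{thm}

In all our applications $J$ is logarithmic. The proof has two parts.
\begin{itemize}
\item We order the vertices so that a robber who is kept off an initial segment can reach only a few of its vertices in the near future.
\item Two teams take turns guarding those vertices, and each turn lengthens the segment by one.
\end{itemize}

\begin{proof}
Put $T=3JD$, and let $v_1,\dots,v_n$ be an order witnessing $\scol_{4T}(G)\leq s$. Write $S_k=\{v_1,\dots,v_k\}$ and $S_0=\emptyset$. For $k\in[n]$ and $x\notin S_{k-1}$, let $A_k(x)$ consist of $v_k$ together with the vertices of $S_{k-1}$ that are joined to $x$ by a path of length at most $2T$ with no other vertex in $S_{k-1}$.

\begin{claim}\label{claim:small}
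$|A_k(x)|\leq s$.
\end{claim}

\begin{proof}
Let $B$ be the set of vertices at distance less than $2T$ from $x$ in $G-S_{k-1}$, and let $y$ be the least vertex of $B$. Each $u\in A_k(x)\cap S_{k-1}$ is joined to $y$ by a walk through $x$ of length less than $4T$, all of whose other vertices lie in $B$. This walk contains a $y$--$u$ path whose internal vertices are greater than $y$. Also $u<y$. So $u$ is strongly $4T$-reachable from $y$ and different from $y$, and there are at most $s-1$ such vertices.
\end{proof}

We use two teams, each of the size given by Corollary~\ref{cor:window}. For $k=1,\dots,n$, \emph{mission $k$} starts at time $(k-1)T$. Its purpose is to guard $A_k(x_{(k-1)T})$ during $[kT,(k+1)T]$, which is possible by Claim~\ref{claim:small} and Corollary~\ref{cor:window}. One team carries out the odd missions and the other the even ones. Each mission ends just as the next mission of the same team begins. Suppose that the robber is never captured.

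\begin{claim}\label{claim:sweep}
For each $k\in[0,n]$, the robber is outside $S_k$ at all times in $[kT,(k+1)T]$.
\end{claim}

\begin{proof}
This is trivial for $k=0$. Suppose that it holds for $k-1$. Then $x_{(k-1)T}\notin S_{k-1}$, so mission $k$ is well defined. Suppose that $i$ is the first time in $[kT,(k+1)T]$ with $x_i\in S_k$. The robber is outside $S_{k-1}$ at all times in $[(k-1)T,i-1]$, and $i-(k-1)T\leq2T$. Hence $x_i\in A_k(x_{(k-1)T})$ and he is captured, a contradiction.
\end{proof}

Since $S_n=V(G)$, Claim~\ref{claim:sweep} with $k=n$ is impossible. So the cops win.
\end{proof}

\subsection{Key ideas of the proof}\label{subsec:ideas}
We indicate which parts of the argument come from earlier work and which do not.

\begin{enumerate}
\item The idea of making one cop intercept a random robber with probability about $n^{-1/2}$, and of measuring his cost by mutual information, is due to Erde \cite{Erde}. So is the use of averaging to find a time at which the cop can travel cheaply. Erde's cop walks backwards along a predicted trajectory, and his estimate needs every position of the robber to have small entropy. Our cop imitates the robber instead, so only the entropy of the target matters. This is what allows a structural parameter to replace $n$.

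\item Erde takes a union bound over all walks. In the secret game the robber may react to the cop, and the imitation copies these reactions too. We therefore need a union bound only over itineraries. Sampling a move from its conditional law is a standard device of information complexity. The symmetry argument in Claim~\ref{claim:one} is an entropic relative of a well-known fact about two-party coin flipping: the probabilities with which the parties can force an outcome have product at least its honest probability.

\item The sets $X_k$ in Lemma~\ref{lem:checkpoints} are built as in the closure lemma of Drange et al.\ \cite{Drange}, and the alternating squads resemble the patrols of \cite{Bose}. We never close the sequence $X_0\subseteq X_1\subseteq\cdots$. It grows exponentially, which is affordable because only $\log|X|$ enters Theorem~\ref{thm:intercept}.

\item Sweeping along a vertex order is the usual way to relate colouring numbers to pursuit games with teleporting cops \cite{Tor,Hick}. By itself it would need about $s$ cops, and would give nothing better than Theorem~\ref{thm:andreae}.
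\end{enumerate}

\section{Applications}\label{sec:applications}

Throughout this section, $G$ is a connected graph with $n\geq2$ vertices and diameter $D$.

\subsection{A simplified version of the main result}
Van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz bounded the strong colouring numbers of $H$-minor-free graphs.

\begin{thm}\cite{vdH}\label{thm:vdH}
Let $H$ and $h$ be as in Theorem~\ref{thm:andreae}, and suppose that $m=|E(H-h)|\geq1$. Every $H$-minor-free graph $F$ satisfies $\scol_r(F)\leq m(2r+1)$ for all $r\geq1$.
\end{thm}

This gives a square-root version of Andreae's theorem.

\begin{cor}\label{cor:H}
Let $H$, $h$ and $m$ be as in Theorem~\ref{thm:vdH}, and put $L=\log(2mD)$. If $G$ is $H$-minor-free, then
\begin{enumerate}[(a)]
\item $c(G)=O(\sqrt m\,DL^2\log n)$, and
\item $c(G)=O\bigl(dDL+\sqrt m\,D^3L^3\log(2\beta dD)\bigr)$ if $G$ is $(d,\beta)$-sparse.
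\end{enumerate}
\end{cor}

\begin{proof}
Choose $J=O(L)$ with $2^J\geq150mJ^2D^2$, and apply Theorem~\ref{thm:main} with $s=25mJD$.
\end{proof}

\subsection{Complete graphs}
By the theorem of Kostochka \cite{Kos} and Thomason \cite{Tho}, there is an integer $\delta=O(t\sqrt{\log t})$ such that every $K_t$-minor-free graph $F$ has at most $\delta|V(F)|$ edges.

\begin{proof}[Proof of Theorem~\ref{thm:Kt}]
We check that $G$ is $(2\delta,1)$-sparse. Suppose that $G-Y$ contains $q$ disjoint connected subgraphs, each with at least $2\delta$ neighbours in $Y$. Contracting them gives a minor of $G$ with $q+|Y|$ vertices and at least $2\delta q$ edges. Thus $2\delta q\leq\delta(q+|Y|)$, and so $q\leq|Y|$. Now apply Corollary~\ref{cor:H}(b) with $m=\binom{t-1}2$.
\end{proof}

Corollary~\ref{cor:H}(a) also gives $c(G)=O(tD\log^2(tD)\log n)$. This improves on Andreae's bound for diameters up to about $t/\log n$.

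\begin{cor}\label{cor:exponent}
There is a constant $C$ with the following property. If $C\log t\leq D\leq t^{o(1)}$, then the largest cop number of a connected $K_t$-minor-free graph of diameter at most $D$ is $t^{1+o(1)}$.
\end{cor}

\begin{proof}
The upper bound is Theorem~\ref{thm:Kt}. For the lower bound, take the random graph on $N$ vertices with edge probability $3\ln N/N$. With high probability it is connected, has diameter $O(\log N)$ and has at most $2N\ln N$ edges. Bollob\'as, Kun and Leader \cite{BKL} proved that with high probability its cop number is $N^{1/2+o(1)}$. If $N$ is the largest integer with $2N\ln N<\binom t2$, then this graph has too few edges to contain a $K_t$ minor, and $N^{1/2+o(1)}=t^{1+o(1)}$.
\end{proof}

\subsection{Complete bipartite graphs}

\begin{cor}\label{cor:Kat}
If $G$ is $K_{a,t}$-minor-free $(2\leq a\leq t)$, then $c(G)=O\bigl(a^{3/2}\sqrt t\,D^3\log^4(tD)\bigr)$.
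\end{cor}

\begin{proof}
Let $h$ be a vertex of $K_{a,t}$ in the part of size $a$, so that $m=(a-1)t$. Put $\delta=3at$. By Theorem~\ref{thm:vdH} with $r=1$, every minor of $G$ has a vertex order in which each vertex has at most $\delta$ earlier neighbours.

We show that $G$ is $(a,\delta^a)$-sparse, using a counting argument as in \cite{OOW}. Take $Y$ and a family as in Definition~\ref{def:sparse}, and choose $a$ neighbours in $Y$ for each member. Start with the edgeless graph $F$ on $Y$ and go through the members in turn. If two of the chosen neighbours of a member are not yet adjacent in $F$, join one such pair and call the member \emph{used}.

The resulting graph $F$ is a minor of $G$. It therefore has at most $\delta|Y|$ edges and at most $\delta^{a-1}|Y|$ cliques of size $a$. So at most $\delta|Y|$ members are used. The chosen neighbours of an unused member form a clique in $F$. No clique arises in this way from $t$ members, since these would give a $K_{a,t}$ minor. Hence the family has at most $(\delta+t\delta^{a-1})|Y|\leq\delta^a|Y|$ members. Now apply Corollary~\ref{cor:H}(b).
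\end{proof}

For fixed $a$ and fixed $D\geq3$, this is optimal up to the logarithmic factor. Indeed, the incidence graph of a projective plane of order $q$ has diameter $3$, girth $6$ and degree $q+1$, so its cop number is at least $q+1$ \cite{AF}. It is $K_{a,t}$-minor-free whenever it has at most $t$ vertices, which allows $q=\Omega(\sqrt t)$.

\subsection{Genus and treewidth}

\begin{cor}
If $G$ has genus $g\geq2$, then $c(G)=O(\sqrt g\,D^3\log^4(gD))$. If $G$ has treewidth $k$, then $c(G)=O(\sqrt{kD}\,\log^{3/2}(2kD)\log n)$.
\end{cor}

\begin{proof}
By Euler's formula, a graph of genus $g$ is $K_t$-minor-free as soon as $(t-3)(t-4)>12g$. So the first bound follows from Theorem~\ref{thm:Kt}.

A graph of treewidth $k$ has $\scol_r(G)\leq k+1$ for all $r$. To see this, root a tree-decomposition of width $k$ and order the vertices by the depth of their highest bag. Every vertex strongly reachable from $y$ then lies in the highest bag containing $y$. The second bound follows from Theorem~\ref{thm:main}(a) with $s=k+1$ and $J=O(\log(2kD))$.
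\end{proof}

The random graphs in Corollary~\ref{cor:exponent} have genus $O(N\log N)$, so the exponent $1/2$ of $g$ is optimal.

\subsection{Graphs of arbitrary diameter}
The diameter does not appear in the number of cops in Theorem~\ref{thm:intercept}. This yields two bounds that hold for all diameters.

\begin{cor}\label{cor:vc}
If $G$ has a vertex cover of size $k\geq2$, then $c(G)=O(\sqrt k\log^2k)$. In particular, $O(\sqrt k\log^2k)$ cops suffice when a matching with $k$ edges is forbidden as a minor.
\end{cor}

\begin{proof}
Let $X$ be a vertex cover of size $k$. One cop always moves along a shortest path towards the robber. Measured at the end of each step, their distance never increases, and it decreases whenever the robber stands still. So an uncaptured robber stands still at most $D$ times.

The other cops repeatedly run the strategy of Theorem~\ref{thm:intercept}. They use this $X$, with $\ell=2$, $J=\lceil\log(2k)\rceil$, any admissible intervals, and $\Omega=X\times\{T,T+1\}$ for some $T>\max I_J$. In some run the robber never stands still. During that run he is on $X$ at one of any two consecutive times, so he is captured.

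Finally, a graph with no matching of $k$ edges has a vertex cover of size less than $2k$.
\end{proof}

The proof of Theorem~\ref{thm:intercept} never reverses a walk. It therefore holds verbatim in strongly connected digraphs, where all pieces move along arcs and $D$ is the largest directed distance. Take $X=V(G)$, $\ell=1$, $J=\lceil\log n\rceil$, $I_j=\{jD\}$ and $\Omega=V(G)\times\{JD+1\}$. This shows that a strongly connected digraph on $n$ vertices has cop number $O(\sqrt n\log^2n)$. Frieze, Krivelevich and Loh \cite{FKL} had proved the bound $O(n(\log\log n)^2/\log n)$.

\section{Future directions}

The main problem is to remove the diameter from Theorem~\ref{thm:Kt}. We expect that $t^{1+o(1)}$ cops suffice on every connected $K_t$-minor-free graph, which would imply the conjecture of Bonato and Mohar. Our cop must reach the target in the same step as the robber, so each possible arrival time counts as a separate target. This is wasteful already for subdivisions of cubic graphs in which the edges are given long and unequal lengths. Such graphs are a special case of Mohar's version of Meyniel's conjecture for metric graphs \cite{Mohar}, and seem to be the right place to start.

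It would also be good to remove the factor $\log n$ from the bound for treewidth. Lemma~\ref{lem:checkpoints} does not help there, because graphs of treewidth $k$ may contain arbitrarily many vertices with the same $k$ neighbours.

\end{document}
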